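\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newcommand{\R}{\mathbb{R}}
\newcommand{\diag}{\operatorname{diag}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{observation}[theorem]{Observation}

\begin{document}

\title{Edge-unfolding affine images of polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:}
{\em The distortion of an injective linear map is the ratio of its largest and smallest singular values. By a theorem of Ghomi, every convex $3$-polytope has a linear image with a non-overlapping edge-unfolding. We show that the distortion this requires for polytopes with $n$ vertices is $\Theta(n)$ in the worst case. A stretching by the factor $172n$ always suffices, while for some polytopes no map of distortion at most $cn$ does, where $c>0$ is an absolute constant.}

\section{Introduction}

All \emph{polytopes} in this paper are convex and three-dimensional, and we identify them with their boundaries. Cutting a polytope along a spanning tree of its edges leaves a disc. An \emph{unfolding} lays this disc out isometrically in the plane. We call the unfolding \emph{simple} if it is one-to-one, and the polytope \emph{unfoldable} if some unfolding of it is simple. D\"urer's Problem, named after the drawings in \cite{Duerer} and formulated by Shephard \cite{Shephard}, asks whether all polytopes are unfoldable. The recent papers \cite{Akitaya,ORourke26} list it as open.

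Positive answers are known under metric hypotheses. O'Rourke treated nearly flat, acutely triangulated convex caps \cite{ORourke18}. Among the prismatoids, Radons settled the nested ones \cite{Radons}, and Bian, Demaine and Madhukara the sufficiently tall ones \cite{Bian}. Counterexamples are known for non-convex surfaces with convex facets \cite{Bern,DDE}. Building on work of Tarasov \cite{Tarasov}, Barvinok and Ghomi also gave one for convex surfaces on which a prescribed graph of geodesics takes the place of the edges \cite{BG}.

\subsection{Unfolding after an affine map}

The \emph{stretching} by a factor $\lambda$ along a unit vector $u$ multiplies $u$ by $\lambda$ and fixes $u^\perp$. Ghomi proved that if $u$ is orthogonal to no edge of a polytope $P$, then all sufficiently large stretchings of $P$ along $u$ are unfoldable \cite{Ghomi}. His proof is a limiting argument, and the factor it needs depends on the shape of $P$.

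This suggests a way to measure how far a polytope is from being unfoldable. The \emph{distortion} of an injective linear map is the ratio of its largest and smallest singular values. Let $\lambda(P)$ be the infimum of the distortions of the maps $L$ for which $L(P)$ is unfoldable. Let $\lambda(n)$ be the supremum of $\lambda(P)$ over all polytopes with at most $n$ vertices. Ghomi's theorem says that each $\lambda(P)$ is finite, but gives no bound on $\lambda(n)$. A positive answer to D\"urer's Problem would give $\lambda(n)=1$.

\subsection{Main result}

We determine the order of growth of $\lambda(n)$.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that $cn\le\lambda(n)\le172n$ for all $n\ge4$.
\end{theorem}

Call a polytope \emph{steep} if all its edges make an angle of at most one degree with a common line. The upper bound comes from the following theorem, which involves neither the number of vertices nor the lengths of the edges.

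\begin{theorem}\label{thm:steep}
Every steep polytope is unfoldable.
\end{theorem}

The lower bound holds for all linear maps, not only for stretchings.

\begin{theorem}\label{thm:lower}
There is a constant $C$ with the following property. For every $\lambda\ge1$ there is a polytope $P$ with at most $C\lambda$ vertices such that, for every linear map $L$ of distortion at most $\lambda$, every unfolding of $L(P)$ has two facets with overlapping interiors.
\end{theorem}

In particular, the polytopes in Theorem~\ref{thm:lower} are not unfoldable themselves, so the answer to D\"urer's Problem is negative. Our concern is the rate, and we have not optimized any constant.

For Theorem~\ref{thm:steep} we cut along ascending edges, as Ghomi does. We replace his limit by a comparison of two cones of directions, related to the angle-monotone paths of \cite{ORourke18}. For Theorem~\ref{thm:lower} we use the first-order overlap criterion for nearly flat caps of Tarasov, Barvinok and Ghomi \cite{Tarasov,BG}. We violate it on the true edge graph of a cap, which is obtained by stacking vertices on a nested prismatoid. Placing copies of an obstruction on many facets, so that a cut tree cannot repair them all, is an idea familiar from the non-convex examples \cite{Bern,DDE}.

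\subsection{Content and Structure}

Section~\ref{sec:prelim} describes how cuts open. Section~\ref{sec:steep} proves Theorem~\ref{thm:steep} and the upper bound. Section~\ref{sec:cap} builds the obstruction, and Section~\ref{sec:cover} derives Theorem~\ref{thm:lower} and the lower bound from it.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cut trees and unfoldings}

Let $T$ be a spanning tree of the edges of a polytope $P$. We write $P_T$ for the cut disc and $\bar x$ for the unfolded image of a point $x\in P_T$. Orientations, and the words left and right, refer to a view from outside $P$.

Choose a root of $T$ and direct all its edges toward the root. If $v\to w$ is an edge of $T$, we say that $v$ \emph{exits} to $w$. A vertex $u\neq v$ is \emph{upstream} of $v$ if the path from $u$ to the root contains $v$.

The \emph{curvature} of a vertex is $2\pi$ minus the sum of its facet angles. It is positive, and the curvatures add up to $4\pi$. For an edge $e=v\to w$ of $T$, let $U(e)$ consist of $v$ and the vertices upstream of $v$, and let $\omega(e)$ be their total curvature.

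Walk in $P_T$ from the left side of $e$ around the subtree on $U(e)$ to the right side of $e$, and close the walk by crossing $e$. This loop encloses exactly the vertices in $U(e)$. Writing it as a product of loops around single vertices gives the following standard fact, cf.\ \cite{BG}.

\begin{observation}\label{obs:holonomy}
Glue a copy of the right facet of $e$ to the unfolded left facet along $e$. The unfolded right facet is obtained from this copy by a product of clockwise rotations, one for each $u\in U(e)$. The angle of this rotation is the curvature of $u$, and its center is the image of $u$ developed along a path through facets incident to $U(e)$. In particular, the direction of the right copy of $e$ is that of the left copy turned clockwise by $\omega(e)$.
\end{observation}

\subsection{Flat caps}

A \emph{cap} over a triangle $\Delta$ is a concave, piecewise linear function $f$ on $\Delta$ which vanishes on $\partial\Delta$. We require its regions of linearity to form a triangulation whose only vertices on $\partial\Delta$ are the three corners. The \emph{weight} $k_v>0$ of an interior vertex $v$ is the area of the polygon spanned by the gradients of $f$ on the triangles at $v$. A linear change of coordinates multiplies all weights by the same factor.

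A \emph{drainage} assigns to every interior vertex a neighbor as its exit, in such a way that following exits always leads to a corner. Corners have no exit. The drainage \emph{closes} at an interior vertex $v$ with exit $w$ if
\begin{equation}\label{eq:close}
\Big\langle w-v,\ \sum_{u\text{ upstream of }v}k_u\,(v-u)\Big\rangle<0 .
\end{equation}
It is \emph{open} if it closes nowhere. A cap without an open drainage is called \emph{blocking}.

Now let $\Delta$ be a facet of a polytope and let $a$ be a vector pointing to the outer side of its plane. We \emph{raise} the cap by moving each interior vertex $v$ to $v+\varepsilon f(v)a$. For small $\varepsilon>0$ the result is a convex polytope in which the triangles of the cap replace $\Delta$. A corner of $\Delta$ \emph{enters} the cap if it exits to an interior vertex.

\begin{observation}\label{obs:overlap}
Let the cap be blocking and let $\varepsilon$ be sufficiently small. If the root of $T$ is not an interior vertex of the cap and no corner enters the cap, then two facets of the unfolding have overlapping interiors. The same threshold for $\varepsilon$ works after a sufficiently small perturbation of $\Delta$ and $a$.
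\end{observation}

\begin{proof}
The tree induces a drainage, which closes at some edge $e=v\to w$. Since no corner enters, $U(e)$ consists of interior vertices. Let $\alpha>0$ be the component of $a$ normal to $\Delta$. The raised triangles have slopes $\alpha\varepsilon\nabla f+O(\varepsilon^2)$. The curvature of a vertex is the area of the spherical polygon spanned by its facet normals, so that of $u\in U(e)$ is $\alpha^2\varepsilon^2k_u+O(\varepsilon^3)$. The centers in Observation~\ref{obs:holonomy} are $u+O(\varepsilon)$. Hence the right facet of $e$ is displaced from its glued position by
\[
x\ \mapsto\ x-\alpha^2\varepsilon^2\,J\sum_{u\in U(e)}k_u(x-u)+O(\varepsilon^3),
\]
where $J$ is the counterclockwise quarter turn.

The normal of $e$ that points to the right is $-J(w-v)$. By \eqref{eq:close}, the leading term of the displacement has a negative component along this normal at $x=v$. The same then holds at a fixed interior point $x$ of $e$ near $v$. For small $\varepsilon$, this point of the right facet lands in the interior of the left facet. There are finitely many drainages, the inequalities are strict, and the error terms are locally uniform in $\Delta$ and $a$.
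\end{proof}

\section{Cutting and unfolding steep polytopes}\label{sec:steep}

Let $\theta=\pi/180$, and let all edges of $P$ make an angle of at most $\theta$ with the vertical axis. We direct all edges upward. There is a unique lowest vertex $b$ and a unique highest vertex $t$. Their tangent cones lie in circular cones of half-angle $\theta$, so the facet angles at each of them add up to at most $2\pi\sin\theta$. The total curvature $\kappa$ of all other vertices therefore satisfies
\[
\kappa\le4\pi\sin\theta .
\]

\subsection{Cutting strategy}

Choose a horizontal unit vector $\nu$ such that no facet normal lies in the vertical plane through $\nu$. As $s$ runs through $\R$, the faces of $P$ with outer normal $\nu+s(0,0,1)$ form an ascending path $\Gamma=(e_1,\dots,e_m)$ from $b$ to $t$. We cut $\Gamma$ and, at every vertex not on $\Gamma$, an arbitrary edge that leads upward. This is a spanning tree $T$ with root $t$. For its edges $e\notin\Gamma$ we have $0<\omega(e)\le\kappa$.

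Let $H$ and $V$ be the closed cones of plane vectors within angle $\pi/5$ of $(1,0)$ and $(0,1)$, respectively.

\begin{observation}\label{obs:directions}
After a rotation of the plane, the unfolding of every facet maps its upward edges into $V$ and its horizontal direction, pointing right, into $H$.
\end{observation}

\begin{proof}
We first follow the right side of $\Gamma$. Let $\tau$ be the horizontal unit vector orthogonal to $\nu$ that points to the right of $\Gamma$, and let $a_j$ be the angle between $e_j$ and $\tau$. Then $|a_j-\pi/2|\le\theta$.

Let $v$ be the common vertex of $e_j$ and $e_{j+1}$. The supporting planes that put these two edges on $\Gamma$ are both parallel to $\tau$. On the unit sphere about $v$, the tangent cone of $P$ is thus a convex polygon inside a lune with corners $\pm\tau$. It touches the two sides of the lune in the directions of $-e_j$ and $e_{j+1}$. A convex arc is no longer than a convex path that encloses it and has the same endpoints. So the sums of the facet angles to the right and to the left of $\Gamma$ at $v$ are at most
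\[
(\pi-a_j)+a_{j+1}\qquad\text{and}\qquad a_j+(\pi-a_{j+1}),
\]
respectively. These bounds add up to $2\pi$. Hence the right sum falls short of its bound by some $\delta_v\ge0$ which is at most the curvature of $v$.

Let $\psi_j$ be the polar angle of the unfolded right copy of $e_j$. By Observation~\ref{obs:holonomy},
\[
\psi_{j+1}-\psi_j=a_{j+1}-a_j-\delta_v-\sum\omega(e),
\]
where the sum runs over the cut edges that arrive at $v$ on the right of $\Gamma$. Along all of $\Gamma$ the subtracted terms involve disjoint sets of vertices other than $b$ and $t$. Rotating the plane so that $\psi_1=a_1$, we get $|\psi_j-\pi/2|\le\theta+\kappa$ for all $j$.

Next, intersect $P$ with a horizontal plane that contains no vertex. Traverse the resulting convex polygon from left to right, starting on the right side of $\Gamma$. Let $\chi_i$ be the polar angle of its $i$-th side in the unfolding. Every edge makes an angle within $\theta$ of $\pi/2$ with every horizontal direction, so $|\chi_1|\le2\theta+\kappa$.

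Suppose that sides $i$ and $i+1$ meet on the edge $e$ and make angles $a$ and $a'$ with it. Let $\beta_i$ be the exterior angle of the polygon there. The unit vectors of the two sides differ by a horizontal vector of length at most $\beta_i$. Thus $|\cos a-\cos a'|\le\beta_i\sin\theta$, and so $|a-a'|\le\beta_i\tan\theta$. Moreover, $\chi_{i+1}-\chi_i$ equals $a-a'$ if $e$ is not cut, and $a-a'-\omega(e)$ if it is. Since all paths of $T$ ascend, the cut edges that cross our plane have disjoint sets $U(e)$. Summation gives
\[
|\chi_i|\le2\theta+2\kappa+2\pi\tan\theta<0.59 .
\]
Every facet meets such a plane, and $0.59+\theta<\pi/5$.
\end{proof}

\subsection{Separating the unfolded points}

Let $e\notin\Gamma$ be a cut edge. A point $x\in e$ has a left copy $x^L$ and a right copy $x^R$ in $P_T$. We call $\bar x^R-\bar x^L$ the \emph{gap} at $x$.

Both unfolded copies of $e$ point into $V$. They have the same length, and the right one is turned clockwise by $\omega(e)\le\kappa$. Their difference is therefore a nonzero vector in $H$. The gap at the lower endpoint of $e$ is the sum of the gaps of the cut edges arriving there. By induction, all gaps lie in $H$, and they are nonzero except possibly at lower endpoints.

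Now fix a height above that of $b$. Order the points of $P_T$ at this height from left to right, starting on the right side of $\Gamma$ and ending on its left side. The copies of a vertex appear in the order of the cut edges that arrive at it from below. Going through this order, we move along horizontal segments in facets and jump across gaps of edges not in $\Gamma$. This gives the following.

\begin{observation}\label{obs:level}
If $x$ and $y$ have the same height and $x$ precedes $y$, then $\bar y-\bar x\in H\setminus\{0\}$.
\end{observation}

It remains to compare points $x,y\in P_T$ such that the height $h$ of $y$ exceeds that of $x$. Walk from $x$ in a straight line to the highest vertex of a facet containing $x$, and from there along $T$. Stop at height $h$. The first segment is a nonnegative combination of upward edges of its facet, so it unfolds into $V$.

\textbf{Case 1:} The walk stops on the first segment, at a point $x'$. Then $\bar x'-\bar x\in V\setminus\{0\}$ and $\bar y-\bar x'\in H\cup(-H)$. As $V$ meets $H\cup(-H)$ only in $0$, we have $\bar y\ne\bar x$.

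\textbf{Case 2:} The walk stops on a cut edge $e\notin\Gamma$, at a point with copies $x^L$ and $x^R$. These copies are consecutive in the order at height $h$. Suppose first that $y$ equals or follows $x^R$. Follow the right side of every cut edge of the walk. Each edge contributes a vector in $V$. At each vertex we jump to its rightmost copy, which contributes a sum of gaps. Together with Observation~\ref{obs:level} this gives
\[
\bar y-\bar x\in(V\setminus\{0\})+H ,
\]
and this set does not contain $0$. Otherwise $y$ equals or precedes $x^L$. Then we follow the left sides and obtain $\bar y-\bar x\in(V\setminus\{0\})-H$, which does not contain $0$ either.

\textbf{Case 3:} The walk stops on an edge of $\Gamma$. If it joined $\Gamma$ from the right, follow the right sides as in Case~2. All jumps cross edges not in $\Gamma$ from left to right, and we arrive at the first point of the order at height $h$. So again $\bar y-\bar x\in(V\setminus\{0\})+H$. If it joined $\Gamma$ from the left, we follow the left sides and arrive at the last point of the order. Then $\bar y-\bar x\in(V\setminus\{0\})-H$.

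The unfolding is therefore one-to-one, which proves Theorem~\ref{thm:steep}.

\subsection{Choosing the direction}

Let $P$ be any polytope with at most $n$ vertices, and let $u$ be a uniformly random unit vector. If $e$ is the unit vector of an edge, then $\langle e,u\rangle$ is uniformly distributed on $[-1,1]$. After the stretching by $\lambda$ along $u$, this edge is within angle $\theta$ of the line $\R u$ provided that $|\langle e,u\rangle|\ge\cot\theta/\lambda$. There are at most $3n-6$ edges and $\cot\theta<57.3$. So the stretched polytope fails to be steep with probability less than $172n/\lambda$. Taking $\lambda=172n$ proves the upper bound in Theorem~\ref{thm:main}.

\section{Building a blocking cap}\label{sec:cap}

We construct a blocking cap with $48$ interior vertices over an equilateral triangle. Three of these vertices form a \emph{core} triangle. The others force any core vertex that has no core vertex upstream to exit to the next one. This will be incompatible with the odd length of the triangle.

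\subsection{Placing the vertices}

To \emph{stack} a point inside a triangle of a cap means to lift it slightly above the graph, so that the triangle is replaced by three. We first fix the positions of all points, cf.\ Figure~\ref{fig:cap}, and choose their heights afterwards. Indices $i$ are taken modulo $3$, and $\rho=1/1000$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.95]
\coordinate (B0) at (0:3.2); \coordinate (B1) at (120:3.2); \coordinate (B2) at (240:3.2);
\coordinate (v0) at (-10:0.7); \coordinate (v1) at (110:0.7); \coordinate (v2) at (230:0.7);
\begin{scope}[shift={(v0)}]\fill[gray] (0,0)--(-87:0.9)--(-73:0.9)--cycle;\end{scope}
\begin{scope}[shift={(v1)}]\fill[gray] (0,0)--(33:0.9)--(47:0.9)--cycle;\end{scope}
\begin{scope}[shift={(v2)}]\fill[gray] (0,0)--(153:0.9)--(167:0.9)--cycle;\end{scope}
\draw[thick] (B0)--(B1)--(B2)--cycle (v0)--(v1)--(v2)--cycle;
\draw (B2)--(v0)--(B0)--(v1)--(B1)--(v2)--(B2);
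\node[right] at (B0) {$B_0$}; \node[above] at (B1) {$B_1$}; \node[below] at (B2) {$B_2$};
\node at (1.05,-0.35) {$v_0$}; \node at (-0.2,1.1) {$v_1$}; \node at (-0.85,-0.72) {$v_2$};
\end{tikzpicture}
\hfill
\begin{tikzpicture}[xscale=1.25,yscale=1.1]
\coordinate (C) at (0,5); \coordinate (A) at (-3.6,0); \coordinate (B) at (1.4,0);
\coordinate (p) at (0.4,1.7); \coordinate (q) at (-1.0,1.4);
\coordinate (r) at (-1.7,2.3); \coordinate (s) at (-1.1,2.25);
\coordinate (r2) at (-0.55,2.3); \coordinate (s2) at (0.02,2.35);
\draw[thick] (A)--(B)--(C)--cycle (A)--(p)--(B) (p)--(C) (A)--(q)--(p) (q)--(C);
\draw (A)--(r)--(q)--(s)--(r)--(C)--(s) (q)--(r2)--(p)--(s2)--(r2)--(C)--(s2);
\node[above] at (C) {$C$}; \node[below] at (A) {$A$}; \node[below] at (B) {$B$};
\node at (0.35,1.35) {$p$};
\foreach \x/\l in {q/q,r/r,s/s,r2/r',s2/s'} \node[fill=white,inner sep=1pt] at (\x) {$\l$};
\end{tikzpicture}
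\caption{Left: the core with the three shaded sectors. Right: the edges of a funnel. Lengths and angles are not to scale.}\label{fig:cap}
\end{figure}

\emph{The core.} Let $B_i$ have modulus $1$ and polar angle $120^\circ i$. Let $v_i$ have modulus $\rho$ and polar angle $120^\circ i-10^\circ$. Lift the $v_i$ to height $1$ and take the convex hull with the $B_i$. This nested prismatoid defines a cap whose triangles are $v_0v_1v_2$, the $v_iB_iB_{i-1}$ and the $v_iv_{i+1}B_i$. Seen from $v_i$ and measured from the polar angle $120^\circ i$, the neighbors $B_i$, $B_{i-1}$, $v_{i-1}$ and $v_{i+1}$ lie in the directions
\[
0^\circ,\quad-120^\circ,\quad-160^\circ,\quad140^\circ,
\]
with an error of less than $1^\circ$. The \emph{sector} $S_i$ consists of the points seen from $v_i$ in a direction between $-85^\circ$ and $-75^\circ$.

\emph{The fans.} Let $w_1,w_2,w_3$ be the points at distance $\rho$ from $v_i$ in the directions $-75^\circ$, $-80^\circ$, $-85^\circ$. We call them the \emph{fan} of $v_i$. Stack $w_2$ in $v_iB_iB_{i-1}$. Then stack $w_1$ in $v_iB_iw_2$ and $w_3$ in $v_iw_2B_{i-1}$. They lie inside these triangles because the angles at $w_2$ are obtuse. This creates two isosceles triangles $v_iw_1w_2$ and $v_iw_2w_3$ with apex angle $5^\circ$.

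\emph{Hooks.} Let $YXC$ be a triangle whose angles at $X$ and $C$ are acute. The altitude from $Y$ then has its foot inside the side $XC$. Move this foot slightly toward $C$, and then very slightly into the triangle, to get a point $r$. The angles $YrX$ and $rYX$ are acute. Choose $s$ inside $YrC$ so close to the midpoint of $Yr$ that the angles $srX$ and $sYX$ are acute too. Stacking $r$ and then $s$ gives a \emph{hook} for $(Y,X,C)$. The neighbors of $s$ are $Y,r,C$, and those of $r$ are $Y,X,C,s$.

\emph{Funnels.} Let $CAB$ be one of the six isosceles triangles, with apex $C=v_i$. Stack the point $p$ on its axis at distance $\rho/2$ from $C$. Next, stack a point $q$ in $CAp$. We take it very close to $p$ and such that $\angle Cpq=135^\circ$. The angles $qpA$, $qpB$ and $pqC$ are then close to $40^\circ$, $50^\circ$ and $45^\circ$. Finally, add a hook $r,s$ for $(q,A,C)$ and a hook $r',s'$ for $(p,q,C)$. The six vertices $p,q,r,s,r',s'$ form a \emph{funnel}.

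Only $p,q,r$ among the funnel vertices are adjacent to $A$ or $B$. Their distance from $C$ is close to $\rho/2$, so their distance from each vertex of the fan exceeds $\rho/3$. The fan itself has diameter less than $\rho/5$. We summarize the angles that we need.

\begin{observation}\label{obs:angles}
The following angles are acute.
\begin{enumerate}
\item[(a)] In a hook, $YrX$, $srX$, $rYX$ and $sYX$.
\item[(b)] In a funnel, $qpA$ and $qpB$.
\item[(c)] The angles $CAu$ and $CBu$ for every vertex $u$ of the funnel in $CAB$.
\item[(d)] The angles $wuw'$, where $u\in\{p,q,r\}$ and $w,w'$ belong to the fan of $C$.
\item[(e)] The angles $uv_ix$, where $u\in S_i$ and $x$ is any neighbor of $v_i$ other than $v_{i+1}$.
\end{enumerate}
\end{observation}

\subsection{Choosing the weights}

We order the interior vertices by \emph{age}. The core vertices are the oldest and all have the same age. Then come the fans, and then the funnels, each in the order of construction given above. Within a funnel this order is $p,q,r,s,r',s'$. If there is a unique oldest vertex upstream of $v$, we call it the \emph{leader} of $v$.

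\begin{observation}\label{obs:leader}
The heights can be chosen so that the following holds in every open drainage. If $v$ has leader $\ell$ and exit $w$, then the angle $\ell vw$ is not acute.
\end{observation}

\begin{proof}
There are finitely many triples $\ell,v,w$ with an acute angle at $v$. So there is a $\delta>0$ such that, for each of them, the term of $\ell$ forces \eqref{eq:close} whenever the other upstream vertices have total weight less than $\delta k_\ell$. Stacking a point at height $\eta$ above the current graph gives it a positive weight of order $\eta^2$ and changes the existing weights by $O(\eta)$. We stack in the order of age and let these heights decrease fast enough. Then the vertices younger than any given $\ell$ have total weight less than $\delta k_\ell$.
\end{proof}

\subsection{Following the cuts}

Suppose that the cap has an open drainage. We apply Observation~\ref{obs:leader} to the angles in Observation~\ref{obs:angles} until we reach a contradiction. Two vertices are \emph{joined} if one exits to the other.

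\begin{observation}\label{obs:hook}
Consider a hook for $(Y,X,C)$ in which $C$ is joined to neither $r$ nor $s$. If no vertex older than $Y$ is upstream of $Y$, then $Y$ exits to neither $r$ nor $s$, and one of $r,s$ exits to $Y$.
\end{observation}

\begin{proof}
If $Y$ exits to $r$ or $s$, its path can leave the hook only along $r\to X$. Then $Y$ is the leader of $r$, contrary to (a). So $Y$ does not exit into the hook. If neither $r$ nor $s$ exits to $Y$, then $s\to r\to X$. Now $s$ is the only vertex upstream of $r$, which again contradicts (a).
\end{proof}

\begin{observation}\label{obs:funnel}
If no core vertex is upstream of the core vertex $C$, then $C$ is joined to a vertex of each of its two funnels.
\end{observation}

\begin{proof}
Suppose that $C$ is joined to no vertex of the funnel in $CAB$. We first show that neither $A$ nor $B$ exits into this funnel. If one of them does, then $C$ is not upstream of it, since $C$ would be its leader, contrary to (c). The other core vertices can reach $A$ and $B$ only through $C$. Hence no core vertex is upstream of any vertex of the funnel. The path that entered the funnel leaves it along an edge from some $u\in\{p,q,r\}$ to $A$ or $B$. The leader of $u$ belongs to the fan, contrary to (d).

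Thus everything upstream of a vertex of the funnel lies in the funnel. In particular, Observation~\ref{obs:hook} applies to $p$ and the hook $r',s'$. So $p$ does not exit into this hook, and one of $r',s'$ exits to $p$. The vertices $r$ and $s$ can reach $p$ only through $q$. If $p$ exited to $q$, its leader would therefore be $r'$ or $s'$, contrary to (a). It follows that $p$ exits to $A$ or $B$.

Consequently $p$ is not upstream of $q$, and Observation~\ref{obs:hook} applies to $q$ and the hook $r,s$. So $q$ does not exit into this hook, and its leader is $r$ or $s$. By (a), $q$ does not exit to $A$. It therefore exits to $p$ or to $r'$, and from $r'$ its path can only continue to $p$, possibly through $s'$. In both cases $q$ is the leader of $p$. This contradicts (b).
\end{proof}

Let $v_i$ have no core vertex upstream. It has only one exit, so by Observation~\ref{obs:funnel} a vertex of at least one of its funnels exits to it. Hence $v_i$ has a leader. This leader belongs to the fan or to the funnels of $v_i$, so it lies in $S_i$. By (e), $v_i$ exits to $v_{i+1}$.

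A drainage has no cycles, so there is such a vertex, say $v_0$, and $v_0\to v_1$. Some core vertex is upstream of $v_2$, for otherwise $v_2\to v_0$. A path can pass from one core vertex to the next only along an edge of the core. Since $v_0$ exits to $v_1$, we must have $v_1\to v_2$. But then $v_0$ is the leader of $v_1$, and the angle $v_0v_1v_2$ is $60^\circ$. This is the desired contradiction.

There are finitely many drainages, and \eqref{eq:close} is a strict inequality that is invariant under similarities. So we have proved a little more.

\begin{observation}\label{obs:blocking}
There are a cap with $48$ interior vertices over an equilateral triangle and an $\eta>0$ such that the image of the cap under every linear map of distortion at most $1+2\eta$ is blocking.
\end{observation}

\section{Placing caps for all distortions}\label{sec:cover}

Fix $\lambda\ge1$. We first show that $O(\lambda)$ shapes of caps suffice to anticipate all maps of distortion at most $\lambda$.

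\begin{observation}\label{obs:net}
There are invertible linear maps $M_1,\dots,M_k$ of $\R^2$, with $k\le C_0\lambda$ for an absolute constant $C_0$, that have the following property. For every linear map $L\colon\R^2\to\R^3$ of distortion at most $\lambda$, some $LM_j$ has distortion at most $1+\eta$.
\end{observation}

\begin{proof}
Write $R_\alpha$ for the rotation by $\alpha$, and fix a small $\delta>0$. Take all maps $R_{\alpha'}\diag(1/\mu',1)$, where $\mu'\le\lambda$ is a nonnegative integer power of $1+\delta$ and $\alpha'\in[0,\pi)$ is a multiple of $\delta/\mu'$. Summing a geometric series, we see that there are $O(\lambda/\delta^2)$ of them.

Up to a similarity of its image, $L$ equals $\diag(\mu,1)R_{-\alpha}$ with $1\le\mu\le\lambda$ and $\alpha\in[0,\pi)$. Choose $\mu'\le\mu<(1+\delta)\mu'$, and choose $\alpha'$ so that $\varphi=\alpha'-\alpha$ satisfies $|\varphi|\le\delta/\mu'$. Then
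\[
\diag(\mu,1)\,R_\varphi\,\diag(1/\mu',1)=
\begin{pmatrix}(\mu/\mu')\cos\varphi&-\mu\sin\varphi\\(1/\mu')\sin\varphi&\cos\varphi\end{pmatrix}
\]
differs from the identity by at most $2\delta$ in each entry. It suffices to choose $\delta$ small in terms of $\eta$.
\end{proof}

Subdivide an equilateral triangle of side $4$ into $16$ unit triangles, and let $\Lambda$ be the set of their $15$ vertices. Put a copy of the cap from Observation~\ref{obs:blocking} on each unit triangle. Choose distinct points $c_1,\dots,c_k\in\R^2$. For $\sigma,\gamma>0$, let $Q$ be the convex hull of the points
\[
\Big(c_j+\sigma M_jx,\ \ -\gamma\big(|c_j|^2+2\sigma\langle c_j,M_jx\rangle+\sigma^2|x|^2\big)\Big),
\qquad x\in\Lambda,\ \ 1\le j\le k .
\]
We call the $15$ points with index $j$ the $j$-th \emph{patch}.

A patch is an affine image of the lift $x\mapsto(x,-|x|^2)$ of $\Lambda$. The circumdisc of a unit triangle contains no further point of $\Lambda$. Hence each unit triangle lifts to an upper facet of the convex hull of its patch. As $\sigma\to0$, the plane of this facet tends to the tangent plane of the paraboloid $z=-\gamma|x|^2$ over $c_j$. The other patches tend to points strictly below that plane. So for a small $\sigma$, which does not depend on $\gamma$, all $16k$ lifted triangles are facets of $Q$.

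Let $\mathcal L$ be the compact set of linear maps of $\R^3$ with norm $1$ and distortion at most $\lambda$. For $L\in\mathcal L$, the restriction of $L$ to the horizontal plane also has distortion at most $\lambda$. Choose $j$ for this restriction by Observation~\ref{obs:net}. As $\gamma\to0$, the facets of the patches become horizontal. Thus, for a small $\gamma$ that does not depend on $L$, each of the $16$ facets of the $j$-th patch of $L(Q)$ is the image of a unit triangle under a map of distortion at most $1+2\eta$. By Observation~\ref{obs:blocking}, all $16$ caps of this patch are then blocking.

Let $P$ be obtained from $Q$ by raising all $16k$ caps vertically with a small parameter $\varepsilon$. Then $L(P)$ is obtained from $L(Q)$ by raising the image caps along the vector $L(0,0,1)$. Since $\mathcal L$ is compact, one $\varepsilon$ is small enough for Observation~\ref{obs:overlap} to apply, for every $L\in\mathcal L$, to all caps of some patch. The number of vertices of $P$ is at most
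\[
(15+16\cdot48)\,k=783k\le783\,C_0\lambda .
\]

Now take $L\in\mathcal L$ and any spanning tree of the edges of $L(P)$. Root it at a vertex of $L(Q)$. The patch selected for $L$ has $16$ caps, but these have only $15$ corners in total, and each corner has at most one exit. So one of the caps is entered by none of its corners. By Observation~\ref{obs:overlap}, the unfolding has two facets with overlapping interiors. This proves Theorem~\ref{thm:lower} with $C=783\,C_0$.

For $n\ge C$, Theorem~\ref{thm:lower} with $\lambda=n/C$ gives $\lambda(n)\ge n/C$. For smaller $n$ this holds because $\lambda(n)\ge1$. Together with Section~\ref{sec:steep}, this finishes the proof of Theorem~\ref{thm:main}.

\begin{thebibliography}{ADF+26}

\bibitem[ADF+26]{Akitaya}
MIT CompGeom Group, H.~A. Akitaya, E.~D. Demaine, F.~Frei, S.~Langerman, A.~Lubiw, and J.~O'Rourke.
Overlapping unfoldings of cones and convex polyhedra. arXiv:2607.09606, 2026.

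\bibitem[BDE+03]{Bern}
M.~Bern, E.~D. Demaine, D.~Eppstein, E.~Kuo, A.~Mantler, and J.~Snoeyink.
Ununfoldable polyhedra with convex faces. \emph{Comput. Geom.}, 24:51--62, 2003.

\bibitem[BDM21]{Bian}
V.~Bian, E.~D. Demaine, and R.~Madhukara.
Edge-unfolding prismatoids: tall or rectangular base. arXiv:2106.14262, 2021.

\bibitem[BG20]{BG}
N.~Barvinok and M.~Ghomi.
Pseudo-edge unfoldings of convex polyhedra. \emph{Discrete Comput. Geom.}, 64:671--689, 2020.

\bibitem[DDE20]{DDE}
E.~D. Demaine, M.~L. Demaine, and D.~Eppstein.
Acutely triangulated, stacked, and very ununfoldable polyhedra. In \emph{Proc. 32nd Canadian Conference on Computational Geometry}, 2020.

\bibitem[D\"ur25]{Duerer}
A.~D\"urer. \emph{Underweysung der Messung}. Nuremberg, 1525.

\bibitem[Gho14]{Ghomi}
M.~Ghomi. Affine unfoldings of convex polyhedra. \emph{Geom. Topol.}, 18:3055--3090, 2014.

\bibitem[O'R18]{ORourke18}
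J.~O'Rourke. Edge-unfolding nearly flat convex caps. In \emph{Proc. 34th Symposium on Computational Geometry}, 2018. arXiv:1707.01006.

\bibitem[O'R26]{ORourke26}
J.~O'Rourke. Prismatoid band-unfolding revisited. arXiv:2603.09813, 2026.

\bibitem[Rad21]{Radons}
M.~Radons. Edge-unfolding nested prismatoids. arXiv:2105.00555, 2021.

\bibitem[She75]{Shephard}
G.~C. Shephard. Convex polytopes with convex nets. \emph{Math. Proc. Cambridge Philos. Soc.}, 78:389--403, 1975.

\bibitem[Tar08]{Tarasov}
A.~S. Tarasov. Existence of a polyhedron which does not have a non-overlapping pseudo-edge unfolding. arXiv:0806.2360, 2008.

\end{thebibliography}

\end{document}
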